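\documentclass[12pt,reqno]{amsart}
\usepackage{a4,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\let\Re\undefined \let\Im\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Dom}{Dom}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\err}{\mathfrak e}
\newcommand{\eps}{\epsilon}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Extended states for band matrices of fixed width]{Extended states for random band matrices of fixed width up to the mobility edge of the Bethe lattice}
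\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study band matrices over $\Z^d$, $d\ge5$, whose off-diagonal blocks are sums of $W\times W$ permutation matrices and whose diagonal entries are independent Cauchy variables. Given a compact interval in the delocalized phase of the Anderson model on the Bethe lattice of the same degree, we prove that the band matrix has purely absolutely continuous spectrum there for every large fixed $W$. The disorder need not be weak: the result covers resonant delocalization, far outside the spectrum of the hopping term. At all energies the order parameter converges to that of the Bethe lattice, which we show to be continuous. The proof rests on a finite-scale criterion for extended states. It uses no perturbation theory in the disorder and no quantitative information about the tree.
\end{abstract}

\maketitle
\tableofcontents

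\section{Statement of the problem and results}\label{sec:intro}

A random band matrix (RBM) of fixed width is a finite-range random operator, and it should behave like the Anderson model in the same dimension. For $d=1$, Brodie and Hislop \cite{BH} confirmed this by proving Poisson statistics. Their method extends to higher dimensions at energies where localization bounds hold, and they left open which energies these are. For $d\ge3$ this is the problem of the mobility edge.

Much is known when the width grows with the volume. The transition for $d=1$ is established in \cite{YY,ER,Dr,FZ}, and delocalization for $d\ge3$ in \cite{DYYY}. For a fixed operator on $\Z^d$, localization at large disorder or extreme energies is classical \cite{AM}. Absolutely continuous spectrum was obtained only recently, in the preprint \cite{OA}. That work treats the Anderson model in $d\ge3$ with uniform potential, on an interval inside the free band, at sufficiently weak disorder. Its induction starts from the free resolvent, so it does not reach the transition.

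The standard approximation to the mobility edge, due to Abou-Chacra, Anderson and Thouless \cite{AAT}, replaces the lattice by a tree. On the tree, Klein \cite{Kl} proved delocalization at weak disorder. Aizenman and Warzel \cite{AW} showed that resonances sustain it far beyond that regime. For large degree, Bapst \cite{Ba} and Aggarwal and Lopatto \cite{AL} located the mobility edge; see \cite{LL} for consequences on random regular graphs. The arguments for resonant delocalization use exponential growth and the absence of loops, and a Euclidean lattice has neither property.

In this paper we show that the whole delocalized phase of the tree persists for fixed-width RBM in dimension $d\ge5$. To our knowledge, extended states on a Euclidean lattice with an iid potential were previously known only at weak disorder.

\subsection{The main result for fixed-width RBM}

Fix $k\ge1$ and $\kappa>0$. For $1\le j\le d$, let $B_j$ be a sum of $k$ permutation matrices of size $W$. On $\ell^2(\Z^d;\C^W)$ define
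\begin{equation}\label{eq:H}
(H_W\psi)(a)=\kappa\sum_{j=1}^d\big(B_j\psi(a+e_j)+B_j^T\psi(a-e_j)\big)+V_a\psi(a).
\end{equation}
The matrices $V_a$ are diagonal, with independent entries $v_x$ of density $1/\pi(1+v^2)$. Thus $H_W$ is the Anderson model with Lloyd's potential \cite{Ll} on a periodic graph $\G_W$ with vertex set $\Z^d\times\{1,\dots,W\}$ and degree $K+1=2dk$. Let $\T$ be the $(K+1)$-regular tree.

\medskip
\noindent\textbf{Assumption 1:} \textit{As $W\to\infty$,
\begin{enumerate}
\item for each $R$, the fraction of vertices of $\G_W$ that lie on a cycle of length at most $R$ tends to zero;
\item the spectral gap of the graph Laplacian of the subgraph $\{0,1\}^d\times\{1,\dots,W\}$ stays bounded below.
\end{enumerate}}

Independent uniform permutations satisfy both conditions with probability tending to one. For (2) this follows from \cite{BC}.

For the Anderson model on $\G_W$ or on $\T$, with the same $\kappa$ and the same law of the potential, write the Green's function as $G_{xx}(z)=(v_x-\gamma_x(z))^{-1}$. The \emph{order parameter} is
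\begin{equation}\label{eq:theta}
\theta(E):=\E\left\{\frac{4\Im\gamma_x(E+i0)}{|\gamma_x(E+i0)+i|^2}\right\}\in[0,1].
\end{equation}
On $\G_W$ we also average over $x$ in a unit cell. We denote the two functions by $\theta_W$ and $\theta_\T$. They are defined for almost every $E$, and $\{\theta>0\}$ is an essential support of the absolutely continuous spectrum.

\begin{theorem}\label{thm:main}
Let $d\ge5$, let $\kappa>0$ be arbitrary, and suppose that Assumption 1 holds.
\begin{enumerate}
\item[(i)] The function $\theta_\T$ has a continuous version, and $\theta_W\to\theta_\T$ in $L^\infty_{\rm loc}(\R)$ as $W\to\infty$.
\item[(ii)] For each compact interval $I\subset\{\theta_\T>0\}$ there is $W_0$ such that, for every fixed $W\ge W_0$, almost surely $I\subset\sigma(H_W)$ and the spectrum of $H_W$ in $I$ is purely absolutely continuous.
\end{enumerate}
\end{theorem}

\subsection{Applications to strong disorder}

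We use two known results on the tree. By the Lyapunov exponent criterion of \cite{AW}, which is explicit for the Cauchy law, $\theta_\T>0$ almost everywhere on
\[
J_1=\Big\{E:\ \frac{E^2}{(K+1)^2}+\frac1{(K-1)^2}<\kappa^2\Big\}.
\]
Next let $g>\pi/4$, let $E_1<(4g/\pi-1)^{1/2}$, and put $\kappa=g/(K\log K)$. For large $K$, $\theta_\T>0$ almost everywhere on $J_2=(-E_1,E_1)$, and the bound on $E_1$ is asymptotically sharp \cite{Ba,AL}. Since $\{\theta_\T>0\}$ is open, we obtain the following.

\begin{corollary}\label{cor:strong}
In either case, for every $\eps>0$ and every large fixed $W$, the spectrum of $H_W$ is almost surely purely absolutely continuous on a finite union of intervals that covers $J_i$ up to measure $\eps$.
\end{corollary}

In the second case the hopping term has norm $O(1/\log K)$, while the potential has width one. The extended states therefore reach far outside the spectrum of the hopping term. The order of $\kappa$ is optimal, since for small $g$ the whole spectrum of $H_W$ is localized \cite{AM}. For every $\kappa$, the extended states coexist with localized states at extreme energies \cite{AM}, where the local statistics are Poisson by the argument of Minami \cite{Mi}.

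\begin{remark}
Where $\theta_\T=0$ we prove that $\theta_W\to0$, but not that $H_W$ is localized. We do not determine the eigenvalue statistics of the extended states. The dimensions $d=3,4$ are not covered, for the reason given below.
\end{remark}

\subsection{Contents of the paper}

We reveal the potential gradually. At time $t$ a fraction $e^{-t}$ of the sites is still unrevealed, and each of these sites carries the absorbing potential $-i$. Their scattering matrix defines an electrical network (section \ref{sec:fund}). When all conductances are small, revealing more sites acts on the network approximately as classical elimination (section \ref{sec:classical}). Section \ref{sec:stable} shows that a network which is well mixed inside boxes stays so for a long time.

Section \ref{sec:criterion} enlarges the boxes and proves the finite-scale criterion, Theorem \ref{thm:criterion}. A box of side $\ell$ contains $W\ell^d$ random variables of bounded influence and $e^{-t}W\ell^d$ unrevealed sites. The network is therefore homogeneous on scale $\ell$ if $e^{-2t}W\ell^d\gg1$. Homogeneity in turn lets $\ell$ grow almost like $e^{t/2}$, and the two facts sustain each other when $d\ge5$. Section \ref{sec:initial} verifies the criterion and proves Theorem \ref{thm:main}. Section \ref{sec:app} lists standard inequalities.

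Several ingredients appear in \cite{OA}: gradual revelation with damping, the Laplacian given by the Ward identity and its Schur complements, the use of fourth powers of resolvent entries, and the preparation of a bad set by revealing good sites near it. Elimination as a matrix martingale goes back to Kyng and Sachdeva \cite{KS}. Expansion was combined with absolutely continuous spectrum of the local limit by Anantharaman and Sabri \cite{AS}. The main new points are that our estimates do not depend on the number of sites, so that qualitative input suffices, and that concentration replaces a spatial multiscale analysis.

\section{Fundamentals: Scattering matrices and conductances}\label{sec:fund}

Unless stated otherwise we work on the torus $\Lambda=(\Z/L\Z)^d\times\{1,\dots,W\}$, with $L$ a power of two, at a fixed real energy $E$. Test functions are real unless stated otherwise. The cut norm of a matrix is $\|M\|_\square=\max_{|f|\le1}\|Mf\|_1$. Constants $c,C$ may change from line to line.

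\subsection{Open sites}

For a set $A\subset\Lambda$ of \emph{open} sites, let $G^A(z)$ be the resolvent with $v_x$ replaced by $-i$ on $A$. It exists almost surely at $z=E$, because all principal submatrices of $H-E$ are almost surely invertible. The Ward identity $\Im G^A=G^A1_A(G^A)^*$ at $z=E$ shows that
\[
S=S^A:=1+2i\,1_AG^A(E)1_A
\]
is a symmetric unitary matrix. Define
\begin{gather*}
P_{xy}=|S_{xy}|^2\ \ (x\ne y),\qquad P_{xx}=0,\qquad w_x=1-|S_{xx}|^2=\sum_yP_{xy},\\
\cL=\diag(w)-P,\qquad \cE(f)=\langle f,\cL f\rangle=\frac12\sum_{x,y}P_{xy}|f_x-f_y|^2 .
\end{gather*}
We write $P_x$ for a row of $P$ and $P(x,Z)=\sum_{y\in Z}P_{xy}$. Note that $\|P\|\le1$ and $\cE(f)\le2\sum w_x|f_x|^2$. A superscript indicates the open set when necessary.

To \emph{close} a site is to restore its potential. We always decide to close a site before looking at its potential. The potentials at the sites that remain open are then still independent Cauchy variables.

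\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] If $(A,v)$ and $(A',v')$ differ at $j$ sites, then
\[
\|\cL-\cL'\|_\square+\|P-P'\|_\square+\|w-w'\|_1\le Cj,\qquad \|P'\|_\HS^2\le8\|P\|_\HS^2+Cj .
\]
\item[(ii)] Close $Z\subset A$, and let $\Delta$ be the change of $S$ on $A\setminus Z$. Then $\|\Delta\|\le2$, the range of $\Delta$ lies in that of the block $S_{A\setminus Z,Z}$, and
\[
\E\Delta=0,\qquad \E\sum_y|\Delta_{xy}|^2=P(x,Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $S-S'$ has rank at most $3j$ and norm at most $2$. Apply this to the diagonal of $S$ and to $\sum f_x|S_{xy}|^2g_y=\tr(fSgS^*)$. For the last bound use $|a+b|^4\le8|a|^4+8|b|^4$.

For (ii), the resolvent identity gives
\[
\Delta=S_{A\setminus Z,Z}(U-S_{ZZ})^{-1}S_{Z,A\setminus Z},\qquad U=\diag\Big(\frac{v_x-i}{v_x+i}\Big).
\]
This is bounded and analytic for $\Im v_x<0$, and it vanishes at $v_Z\equiv-i$. The Cauchy law is harmonic measure seen from $-i$, so $\E\Delta=0$. The last identity follows because rows have norm one before and after closing.
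\end{proof}

Closing a single site $o$ adds $\xi S_{xo}S_{oy}$ to $S_{xy}$. Here $\xi=(u-S_{oo})^{-1}$ with $u$ uniform on the unit circle, so
\[
\E\xi=0,\qquad \E|\xi|^2=1/w_o,\qquad |\xi|\le2/w_o .
\]
The new Laplacian is therefore the Schur complement of $\cL$ at $o$ minus the centered matrix
\begin{equation}\label{eq:noise}
R_o=2\Re\big(\xi\,\mathsf D_o\bar S\,\mathsf D_o\big)+\big(|\xi|^2-w_o^{-1}\big)P_oP_o^T,\qquad \mathsf D_o=\diag(S_{xo}1_{x\neq o}).
\end{equation}
The real part is taken entrywise.

Suppose that $A'$ is reached from $A$ by closing sites one at a time, and let $R=\sum_oR_o$. Extend a function $f$ on $A'$ to $\hat f$ on $A$ by going backwards and setting $\hat f_o=w_o^{-1}\sum_yP_{oy}\hat f_y$, with $P$ and $w$ taken just before $o$ is closed. Then $\max|\hat f|=\max|f|$. Induction on the number of closings gives
\begin{equation}\label{eq:elim}
\cL\hat f=\cL'f+R\hat f,\qquad\quad \cE'(g)\le\cE(g)-\langle g,Rg\rangle\quad\text{for all }g .
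\end{equation}

\subsection{Thinning and the order parameter}

Give the sites independent exponential lifetimes of mean one. To \emph{thin} an open set for time $t$ is to close the sites that die during that time. Let $A(t)$ be obtained in this way from $A(0)=\Lambda$. For this open set put
\[
n(t)=e^{-t}|\Lambda|,\qquad \bar w(t)=\frac{\E\sum_xw_x}{n(t)},\qquad \delta(t)=\frac{\E\|P\|_\HS^2}{n(t)} .
\]
While $x$ is open, $S_{xx}$ is a martingale whose variance grows at the rate $\sum_oP_{xo}^2/w_o$. Hence $-\bar w'\ge\delta$, and
\begin{equation}\label{eq:budget}
\int_0^\infty\delta(t)\,dt\le1 .
\end{equation}

In the next lemma the graph is a torus, $\G_W$ or $\T$, and $\Gamma$ is a vertex or an edge, chosen uniformly modulo translations. For $\Im z>0$, let $s_\Gamma(z,t)$ be the $\Gamma\times\Gamma$ block of $1+2iG^{A(t)\cup\Gamma}(z)$. It is a contraction.

\begin{lemma}\label{lem:local}
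For every real $E$, the limit $s_\Gamma(E,t)=\lim_{\eta\downarrow0}s_\Gamma(E+i\eta,t)$ exists in $L^1$. Its law is jointly continuous in $E$, in $t<\infty$, and in the graph under local convergence. It is a martingale in $t$. The function $\bar w(t)=\E\{1-|s_x(E,t)|^2\}$ decreases as $t\to\infty$ to a limit, which equals $\theta(E)$ for almost every $E$.
\end{lemma}

\begin{proof}
On a torus, let $A=A(t)$ and $\Im z\ge0$. The mean value property, with Fatou's lemma for real $z$, gives
\[
\E\|G^A(z)1_A\|_\HS^2\le\E\tr\Im G^A(z)\le|\Lambda| .
\]
So $1_A(G^A(z)-G^A(z'))1_A$ has expected trace norm at most $|z-z'||\Lambda|$. Summing over the blocks $\Gamma\subset A$ we get
\[
\E\|s_\Gamma(z,t)-s_\Gamma(z',t)\|\le Ce^{2t}|z-z'| .
\]
For $\Im z>0$ the law of $s_\Gamma(z,t)$ is continuous in $t$ and in the graph, by strong resolvent convergence. The bound therefore passes to $\G_W$ and $\T$, and the first two claims follow.

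By the mean value property, $s_\Gamma(z,t)$ is the conditional expectation of $s_\Gamma(z,\infty)$ given the lifetimes and potentials revealed by time $t$. For almost every $E$, the variable $s_x(z,\infty)=(\gamma_x-i)/(\gamma_x+i)$ has a limit at $E+i0$ almost surely. The last claim follows by martingale convergence.
\end{proof}

From now on $\theta(E)$ denotes $\lim_t\bar w(t)$, which is defined for every $E$.

\subsection{Boxes and flatness}

Partition $\Lambda$ into $r$ \emph{boxes} $X$, and write $A_X=A\cap X$. The letter $F$ always denotes a function that is constant on boxes, with $|F|\le1$. We measure the failure of mixing inside boxes by
\[
\Phi(A):=\max_{|f|\le1}\min_F\|Pf-wF\|_1 .
\]
A \emph{labeling} $\sigma$ is a partition of the sites into classes. Its energy is $\cE(\sigma)=\sum_{\sigma(x)\ne\sigma(y)}P_{xy}$. Energy is subadditive under common refinement. If $f$ gives each class an independent random sign, then $\E\cE(f)=\cE(\sigma)$. We call $f$ the \emph{random coloring} of $\sigma$.

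In the rest of this section and in the next two, $n$ is a number with $|A|\le2n$. It is as large as we please in terms of all parameters other than $r$. In the applications this is achieved by letting $L\to\infty$ first.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item[(i)] For $|f|\le1$, $\min_F\sum_xw_x(f_x-F_x)^2\le2\cE(f)+4\Phi$.
\item[(ii)] Let $w\ge\alpha$ on $B\subset A$, and let $\sigma$ be a labeling. All but $\alpha^{-1}(2\cE(\sigma)+4\Phi)$ sites of $B$ carry the most frequent label of their set $B_X$.
\item[(iii)] If $\Phi+r\le\eps n$, then after deleting at most $2\sqrt\eps\,n$ sites, $P$ has at most $r$ singular values above $4\sqrt\eps$. Moreover $\|P\|_\HS^2\le C\sqrt\eps\,n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $F$ optimal in the definition of $\Phi$, and let $b$ be the sum in (i). Pairing $w(f-F)=\cL f+(Pf-wF)$ with $f-F$ gives $b\le(2b\,\cE(f))^{1/2}+2\Phi$, which proves (i).

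For (ii), apply (i) to the random coloring. If the labels have frequencies $\pi_j$ in $B_X$, the expected variance of the coloring on $B_X$ is $1-\sum\pi_j^2\ge1-\max\pi_j$.

For (iii), put $(\Pi f)_x=w_x\sum_X Pf/\sum_Xw$ for $x\in X$. Then $\Pi$ has rank at most $r$ and $\|P-\Pi\|_\square\le2\Phi$. Apply (A1) of section \ref{sec:app} to $P-\Pi$, and delete the sites where $\mu$ or $\nu$ exceeds $1/(\sqrt\eps\,n)$. On the remaining sites $\|P-\Pi\|\le4\sqrt\eps$. Both claims follow.
\end{proof}

\begin{lemma}[Sampling]\label{lem:sample}
Let $\nu_y$, $y\in\mathcal Y$, be nonnegative vectors on a set of at most $2n$ sites, with total masses $w_y\le1$. Let $\psi_y$ be $2$-Lipschitz functions with $\psi_y(0)=0$, and let $\iota_y$ be independent Bernoulli variables of mean $\pi$. Then
\[
\E\max_{|f|\le1,\,F}\Big|\sum_y(\iota_y-\pi)\psi_y\big(\nu_y\cdot f-w_yF_y\big)\Big|\le C\Big(n\pi\sum_y\|\nu_y\|_2^2\Big)^{1/2}+C\big(r\pi|\mathcal Y|\big)^{1/2}.
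\]
\end{lemma}

\begin{proof}
By symmetrization and contraction \cite[Chapters 4 and 6]{LT}, the left side is at most
\[
C\,\E\Big\|\sum_y\pm\iota_y\nu_y\Big\|_1+C\sum_X\E\Big|\sum_{y\in X}\pm\iota_yw_y\Big|,
\]
with independent signs. Now use the Cauchy--Schwarz inequality.
\end{proof}

\section{A classical approximation for thinning}\label{sec:classical}

\begin{prop}\label{prop:step}
Suppose $\E\|P\|_\HS^2\le\delta n$. Keep each $x\in A$ independently with a probability $\pi_x\in[1/M,1]$ fixed in advance, and close the other sites. Mark the resulting objects with a prime. There are absolute constants $c,C$ and a random variable $\err$ with $\E\err\le CM^C\delta^cn$ such that:
\begin{enumerate}
\item[(i)] $\|w'-w\|_{\ell^1(A')}\le\err$;
\item[(ii)] $\cE'(f)\le\cE(f)+\err$ for all $|f|\le1$;
\item[(iii)] every $f$ on $A'$ with $|f|\le1$ has an extension with $|\hat f|\le1$ and $\|\cL\hat f-\cL'f\|_1\le\err$. In particular $\cE(\hat f)\le\cE'(f)+\err$.
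\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\delta$ is small. Put $\lambda=\delta^{1/4}$, $a=\lambda^{1/100}$ and $T=1+\log M$. The site $x$ is to be closed if its exponential clock rings before time $\log(1/\pi_x)$.

\smallskip\noindent
1. Let $w^0$ denote the initial weights. We \emph{freeze} $x$ if $w_x^0<a$, or as soon as $|w_x-w_x^0|>a/2$. We freeze both $x$ and $y$ as soon as $P_{xy}>\lambda$ for two unfrozen sites. Unfrozen open sites are \emph{good}. A good site is closed when its clock rings. The closing of frozen sites is postponed to the end.

Until $x$ freezes, $S_{xx}$ accumulates variance at most $2T\lambda/a$. So the second rule applies to $x$ with probability at most $CT\lambda/a^3$.

For the third rule let $V=\|\tilde P\|_\HS^2$, where $\tilde P_{xy}=P_{xy}(w^0_xw^0_y)^{-1/2}$ on good sites. When $o$ is closed, the mean of $P_{xy}^2$ increases by at most
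\[
CP_{xy}P_{xo}P_{oy}/w_o+Ca^{-4}P_{xo}^2P_{oy}^2 .
\]
Since $\|\tilde P\|\le2$, these increases give $V$ a drift of at most $C\tr\tilde P^3+Ca^{-6}\lambda V\le CV$. Each use of the third rule removes at least $\lambda^2$ from $V$. The expected number of uses is thus at most $CM^C\delta n/(a\lambda)^2$.

Each $w_x$ is a supermartingale. Hence at all times the frozen set $Z$ satisfies
\begin{equation}\label{eq:frozen}
\E\sum_{x\in Z}w_x\le CM^Can .
\end{equation}

\smallskip\noindent
2. Let $S^\circ$ be $S$ restricted to the current good sites, with its diagonal removed. Then $\|S^\circ\|\le2$. Define $P^\circ$ and $R_o^\circ$ by putting $S^\circ$ in place of $S$, keeping the scalar coefficients in \eqref{eq:noise}.

The part of $R_o$ that has a frozen index has expected cut norm at most $CP(o,Z)^{1/2}$. By \eqref{eq:frozen} these parts contribute at most $CM^C\sqrt a\,n$ in total. The diagonal of $\bar S$ contributes a diagonal matrix whose entries are martingales of variance at most $CT\lambda/a$. It remains to bound $\sum_oR_o^\circ$.

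\smallskip\noindent
3. Split the sites at random into $J=\lceil\lambda^{-1/3}\rceil$ groups, independently of the process. As $n$ is large, we may assume that each group has at most $4n/J$ sites. Call a good site $x$ \emph{regular} if $P^\circ_x$ gives mass at most $2/J$ to every group. By Chebyshev's inequality this fails with probability at most $\lambda J^2$. Omitting irregular $o$ and irregular rows from $\sum R_o^\circ$ therefore costs at most $Ca^{-2}\lambda^{1/6}n$ in expected cut norm.

Fix a subset $U$ of one group. Let $m_o$ be the vector $R_o^\circ1_U$ after these omissions. For regular $x$ and $o$,
\[
m_o(x)=2\Re\big(\xi S^\circ_{xo}(\bar S^\circ1_US^\circ)_{xo}\big)+(|\xi|^2-w_o^{-1})P^\circ_{xo}P^\circ(o,U).
\]
For $|u|\le1$ we have
\begin{gather*}
\|m_o\|_2^2\le Ca^{-4}\lambda,\qquad |\langle u,m_o\rangle|\le Ca^{-2}J^{-1/2},\\
\sum_{o\ \rm good}\max_\xi|\langle u,m_o\rangle|^2\le Ca^{-4}J^{-2}n .
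\end{gather*}
The last sum is taken at a fixed time. Its bound follows from (A2), because the regular rows of $S^\circ1_U$ have squared norm at most $2/J$.

Apply Taylor's formula to $\sum_x(b_x^2+\lambda)^{1/2}$ along the partial sums $b$ of $\sum m_o$. This gives
\[
\Big\|\sum_om_o\Big\|_1\le Ca^{-4}\sqrt\lambda\,n+\sum_o\langle u_o,m_o\rangle
\]
with predictable vectors $|u_o|\le1$. By (A3), the last sum exceeds $C'Ta^{-2}J^{-3/2}n$ with probability at most $e^{-4n/J}$, for a large constant $C'$. A group has at most $2^{4n/J}$ subsets, so the bound holds for all of them with probability tending to one. Adding over the groups we obtain
\[
\E\Big\|\sum_oR_o^\circ\Big\|_\square\le CTa^{-4}\big(J\sqrt\lambda+J^{-1/2}\big)n\le CT\lambda^{1/10}n .
\]
On the exceptional event we used $\|R_o^\circ\|_\square\le Ca^{-2}$.

\smallskip\noindent
4. Now close the postponed sites all at once. By Lemma \ref{lem:basic}(ii) and \eqref{eq:frozen}, the change of $S$ on $A'$ has expected trace norm at most $CM^C\sqrt a\,n$. The same bound then holds for the change of $\cL$ in cut norm and of $w$ in $\ell^1$. Statements (ii) and (iii) follow from \eqref{eq:elim}, with $f$ set to zero on the postponed sites in (iii). Statement (i) follows from step 1.
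\end{proof}

For any $F$, statements (i) and (iii) give
\begin{equation}\label{eq:rows}
\big\|(P'f-w'F)-(P\hat f-wF)\big\|_{\ell^1(A')}\le3\err .
\end{equation}
If $\pi_x\equiv1/M$, then Lemma \ref{lem:sample} with $\psi_y=|\cdot|$ yields
\begin{equation}\label{eq:mono}
\E\Phi(A')\le M^{-1}\E\Phi(A)+CM^C\delta^cn+C\sqrt{rn}.
\end{equation}

The next lemma extracts a very flat network from any network with small conductances. Given $A^\circ\subset A$ and a labeling $\sigma$, intersect each set $A^\circ_X$ with each class of $\sigma$. Let $\Dom(\sigma)$ be the union of those intersections that have more than $\frac35|A_X|$ sites.

\begin{lemma}[Extraction]\label{lem:extract}
There is an absolute constant $C_1$ with the following property. Let $s\le1/2$, and suppose that $\E\|P\|_\HS^2$ and $r$ are at most $s^{C_1}n$. Let $A^\circ$ be determined by $S$. Then $S$ determines a labeling $\sigma$ with $\cE(\sigma)\le sn$ such that, if $B'$ is $B=\Dom(\sigma)$ thinned for time $6\log(1/s)$,
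\[
\E\big\{\Phi(B')+\|w^{B'}-w^A\|_{\ell^1(B')}\big\}\le Cs\cdot s^6n .
\]
\end{lemma}

\begin{proof}
Start with the trivial labeling. Consider the potential $\sum_X\sum_j|A_X\cap\sigma^{-1}(j)|^2/|A_X|$, which lies in $[0,2n]$. Refine $\sigma$ by a set $U$ whenever $\cE(1_U)\le s^2n/4$ and the refinement lowers the potential by at least $sn$. This happens at most $2/s$ times, so at the end $\cE(\sigma)\le sn$.

Splitting $B_X$ into parts of sizes $b_1\ge b_2$ lowers the potential by at least $2b_1b_2/|A_X|\ge b_2/2$. Hence every set $U$ satisfies
\[
\min_F\|1_U-F\|_{\ell^1(B)}\le2sn+8s^{-2}\cE(1_U).
\]
Integrate this over the level sets of a function $|u|\le1$, taking $F$ to be the median of $u$ on each $B_X$. Also use $\|\cL u\|_1\le\sum P_{xy}|u_x-u_y|\le2(n\cE(u))^{1/2}$. This gives
\begin{equation}\label{eq:coarea}
\min_F\|Pu-wF\|_{\ell^1(B)}\le Csn+Cs^{-2}(n\cE(u))^{1/2}.
\end{equation}

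Apply Proposition \ref{prop:step} with $\pi_x=s^6$ on $B$ and $\pi_x=s^{12}$ elsewhere. For large $C_1$, both $\E\err$ and the error in Lemma \ref{lem:sample} are at most $Cs^{12}n$. Every $\hat f$ has energy at most $2|A'|+\err$, and this has mean at most $Cs^6n$. So for $u=\hat f$ the right side of \eqref{eq:coarea} is bounded, uniformly in $f$, by a variable of mean $Csn$. Pass to $B'=A'\cap B$ by Lemma \ref{lem:sample} and \eqref{eq:rows}. Finally close $A'\setminus B$, which costs $Cs^{12}n$ by Lemma \ref{lem:basic}(i).
\end{proof}

\section{Stability of flatness}\label{sec:stable}

The bound \eqref{eq:mono} is useful only for times of order $\log(1/\delta)$. We now remove this restriction. For an open set $A$, write $A_t$ for $A$ thinned for time $t$.

\begin{theorem}\label{thm:stable}
For $\alpha>0$ there are $c,\eps_0>0$ and $C_2\ge1$ such that the following holds for $\eps\le\eps_0$. Suppose that $|A|\le\frac32n$, that $\Phi(A)\le\eps n$, and that $w\ge\alpha$ at all but $\eps n$ sites of $A$. If $r\le(\eps e^{-t})^{C_2}n$, then
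\[
\E\big\{\Phi(A_t)+\|w^{A_t}-w^A\|_{\ell^1(A_t)}\big\}\le\eps^c\,e^{-t}n .
\]
\end{theorem}

The main step shows that, after a few sites are sacrificed, thinning makes the conductances smaller.

\begin{lemma}[Cleaning]\label{lem:clean}
For $\alpha>0$ and an integer $D\ge1$ there are $D'$ and $\eps_0$ such that the following holds for $\eps\le\eps_0$. Suppose that $\Phi(A)\le\eps n$, that $w\ge\alpha$ at all but $\eps n$ sites, and that $r\le\eps^{D'}n$. Then one can close a set of expected size at most $\eps^{1/8}n$ so that the remaining set $\tilde A$ satisfies
\[
\E\|P^{\tilde A_t}\|_\HS^2\le\eps^{1/200}e^{-3t/2}n,\qquad 0\le t\le D\log(1/\eps).
\]
\end{lemma}

\begin{proof}
Put $\lambda=\eps^{1/100}$, $b=\log^2(1/\eps)$ and $m=200(D+1)$. Constants may depend on $\alpha$ and $D$. A quantity is \emph{negligible} if its mean is at most $\lambda^pn$, where $p$ can be made as large as we like by the choice of $D'$ and $\eps_0$.

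\smallskip\noindent
1. The open sites are divided into good and bad ones. Let $P^\circ$ be $P$ restricted to the good sites. We maintain three properties.
\begin{enumerate}
\item[(a)] On good sites, $w\ge\alpha-C\lambda^{1/4}$.
\item[(b)] The number $\varrho$ of eigenvalues of $P^\circ$ above $C\lambda^{1/4}$ is negligible.
\item[(c)] $\E\sum_{x,y}(P^\circ_{xy})^m\le C\lambda^{2m-2}n$.
\end{enumerate}
The constants increase a bounded number of times. Initially we declare bad the sites with $w<\alpha$, the sites deleted in Lemma \ref{lem:flat}(iii), and the sites $x$ with $\max_yP_{xy}>\eps^{1/8}$. By that lemma there are at most $C\eps^{1/4}n$ of them, and (a)--(c) hold.

\smallskip\noindent
2. A \emph{run} lasts for a time at most $\lambda^{-12}$. During a run, each site of an adapted set $Y$ of good sites is closed at rate one. Let $j_x$ be the sum of $P_{xo}$ over the sites $o$ closed so far in the run, each term taken just before the closing. We require that $Y$ contain every good site with $j_x\ge2$. A good site turns bad as soon as $j_x>b$, or $S_{xx}$ has moved by more than $\lambda^{1/4}$ during the run. Two good sites turn bad as soon as $P_{xy}>\lambda$.

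We claim that a run preserves (a)--(c) and creates at most $C\lambda^{m-2}n$ bad sites in expectation. Property (a) is clear, so $|\xi|\le C$ at each closing.

Once $j_x\ge2$, the process $e^{j_x/2}1\{x\text{ is good}\}$ is a supermartingale. So $j_x$ exceeds $b$ with probability at most $Ce^{-b/2}$. The increments of $S_{xx}$ are bounded by $CP_{xo}$, and the squares of these bounds sum to at most $C\lambda b$. By (A3), the first two rules therefore affect a negligible number of sites.

\smallskip\noindent
3. To prove (b), let $R_o^\circ$ now be $R_o$ restricted to the sites that are good when $o$ is closed. Since $S$ is unitary and $P^\circ_{xo}\le\lambda$, formula \eqref{eq:noise} gives $(R_o^\circ)^2\le C\lambda\diag(P_o^\circ)$. Hence $\sum_o(R_o^\circ)^2\le C\lambda b$. By (A4), at any given time $R^\circ=\sum R_o^\circ$ has a negligible number of eigenvalues above $\lambda^{1/4}$.

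If $f$ is supported on the current good sites, then $\hat f$ vanishes on all bad sites. By \eqref{eq:elim} the current energy of $f$ is $\langle\hat f,(\cL^0-R^\circ)\hat f\rangle$, where $0$ marks the start of the run. On a subspace of negligible codimension this is at least
\[
\sum_x(w^0_x-C\lambda^{1/4})\hat f_x^2\ge\sum_x(w_x-C'\lambda^{1/4})f_x^2 .
\]
This proves (b) at each time of the run.

The matrix with rows $f_o=((P^\circ_{ox})^{m/2})_x$, $o\in Y$, has norm at most one. So (b) implies
\begin{equation}\label{eq:expand}
\sum_{o\in Y}\langle f_o,P^\circ f_o\rangle\le C\lambda^{1/4}\sum_{o\in Y}\|f_o\|_2^2+\varrho .
\end{equation}
The same holds with $2$ in place of $m$.

\smallskip\noindent
4. To prove (c), let $V=\sum_{x,y}(P^\circ_{xy})^me^{-(j_x+j_y)/b}$. Closing $o$ removes terms of total size at least $\frac14\|f_o\|_2^2$. It multiplies the weight of $(x,y)$ by at most $1-(P_{xo}+P_{oy})/2b$. Since $\E\xi=0$, it increases the mean of $P_{xy}^m$ by at most
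\[
C\big(P_{xy}^{m-1}P_{xo}P_{oy}+P_{xo}^mP_{oy}^m\big).
\]
For any $\rho>0$, according to whether or not $\min(P_{xo},P_{oy})\le\rho P_{xy}$,
\[
P_{xy}^{m-1}P_{xo}P_{oy}\le\rho P_{xy}^m(P_{xo}+P_{oy})+\rho^{2-m}P_{xy}(P_{xo}P_{oy})^{m/2}.
\]
For $\rho=c/b$ the first term is absorbed by the decrease of the weights. Apart from sites turning bad, the drift of $V$ is therefore at most
\[
\sum_{o\in Y}\Big(-\tfrac14\|f_o\|_2^2+Cb^m\langle f_o,P^\circ f_o\rangle+C\|f_o\|_2^4\Big)\le Cb^m\varrho .
\]
Here we used \eqref{eq:expand} and $\|f_o\|_2^2\le\lambda$. The time integral of the right side is negligible, so (c) persists. Each use of the rule $P_{xy}>\lambda$ removes at least $c\lambda^m$ from $V$. This proves the claim of step 2.

\smallskip\noindent
5. We now shrink the bad set. Let $Z$ be the current bad set and put $u_x=P(x,Z)$. Make a run in which $Y$ consists of the good sites with $u_x>\lambda^6$ or $j_x\ge2$. Stop it at an independent uniform time in $[0,\lambda^{-12}]$.

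Closing $o$ lowers the mean of $\cE(1_Z)$ by $u_o^2/w_o\ge u_o^2$, and $0\le\cE(1_Z)\le|Z|$. This has two consequences. First, at the end of the run,
\[
\E\sum_{x\ \rm good}u_x1\{u_x>\lambda^6\}\le\lambda^6\,\E|Z| .
\]
Second, at most $\lambda^{-12}\E|Z|$ sites with $u_o>\lambda^6$ are closed in expectation. Each closing adds at most one to $\sum j_x$, so at most half of the closed sites had $j_o\ge2$. The run thus closes at most $2\lambda^{-12}\E|Z|$ sites in expectation.

Now close all of $Z$, and let $\Delta_x$ be the rows of the resulting change of $S$. Declare $x$ bad if $\|\Delta_x\|_2>\lambda$. By Lemma \ref{lem:basic}(ii), $\|\Delta_x\|_2^2$ is at most four times the $x$th diagonal entry of a projection of rank at most $|Z|$. This projection is known before $Z$ is closed, so at most $4\lambda^{-2}|Z|$ predetermined sites can turn bad. Each does so with probability at most $u_x/\lambda^2$. The expected number of new bad sites is at most
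\[
\lambda^{-2}\big(4\lambda^{-2}\lambda^6+\lambda^6\big)\E|Z|\le5\lambda^2\,\E|Z| .
\]
On the sites that stay good, $w$ changes by at most $C\lambda$, and $P$ changes by a matrix with absolute row sums at most $C\lambda$. Also $\sum_y|\Delta_{xy}|^{2m}\le\lambda^{2m}$. So (a)--(c) persist.

Perform this step $m$ times. The expected size of the bad set becomes at most $C\lambda^{m-2}n$. The expected number of closed sites is at most $C\lambda^{-12}\eps^{1/4}n\le\eps^{1/8}n$. The sites that remain open form $\tilde A$.

\smallskip\noindent
6. Thinning the good sites of $\tilde A$ is a run in which $Y$ is the whole good set. Let $V=\|P^\circ\|_\HS^2$, which is at most $2\lambda n$ at the start. By \eqref{eq:expand} with $m=2$, its drift is at most $-2V+C\lambda^{1/4}V+C\varrho$. So $\E V\le3\lambda e^{-3t/2}n$ for $t\le D\log(1/\eps)$. Including the bad sites, and closing those that have died, adds at most $C\E V+C\lambda^{m-2}n$ by Lemma \ref{lem:basic}(i).
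\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We describe one stage, which replaces $\eps$ by $\eps^2$. Let $D=20C_1+20$, with $C_1$ an integer, and clean $A$ to obtain $\tilde A$. Apply \eqref{eq:mono} and Proposition \ref{prop:step}(i) on successive time intervals of length at most one. By Lemma \ref{lem:clean} the relative errors are summable, and
\begin{equation}\label{eq:stage}
\E\big\{\Phi(\tilde A_t)+\|w^{\tilde A_t}-w^A\|_{\ell^1(\tilde A_t)}\big\}\le\eps^{c_0}e^{-t}n,\qquad t\le D\log(1/\eps),
\end{equation}
for some absolute $c_0\in(0,1)$.

At time $t_*=(D-18)\log(1/\eps)$ apply Lemma \ref{lem:extract} to $\tilde A_{t_*}$, with $s=\eps^3$ and $A^\circ=\{w\ge\alpha-\eps^{c_0/2}\}$. By \eqref{eq:stage} and Lemma \ref{lem:flat}(ii), all but an expected $\eps^{c}e^{-t_*}n$ sites lie in $A^\circ$ and carry the most frequent label of their box. In a box that does not meet $B$, at least two fifths of the sites are exceptional. So $B$ also omits only $C\eps^ce^{-t_*}n$ sites in expectation. By Markov's inequality, with probability $1-C\sqrt\eps$ the set $B'$ satisfies the hypotheses on $\Phi$ and $w$ with parameters
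\[
\eps^2,\qquad \alpha-2\eps^{c_0/2},\qquad \eps^Dn .
\]

Iterate with $\eps_j=\eps^{2^j}$, using the given lifetimes for thinning and auxiliary clocks for all other closings. The lower bound on $w$ stays above $\alpha/2$. A stage $j\ge1$ that starts before time $t$ has $\eps_j\ge e^{-2t}$, so the conditions on $r$ hold if $C_2$ is large. Some stage fails with probability at most $C\sqrt\eps$, and on that event we use the trivial bound.

The remaining lifetimes of the sites closed prematurely are independent of our decisions. So these sites make up an expected fraction at most $C\sum_j\eps_j^c$ of $A_t$. For the same reason, the relative changes of $w$ in the successive stages add up. The theorem follows from \eqref{eq:stage} for the current stage, after reopening the prematurely closed sites by Lemma \ref{lem:basic}(i).
\end{proof}

\section{A finite-scale criterion for extended states}\label{sec:criterion}

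From now on the boxes are products of cubes of side $\ell$ with $\{1,\dots,W\}$, where $\ell$ is a power of two. The open set is $A(t)$ unless we indicate otherwise, and $n=n(t)$. Fix $\alpha\in(0,1)$, let $A^\circ=\{w>\alpha\}$, and put
\begin{gather*}
\phi_1(w)=\min\{1,(w/\alpha-1)_+\},\qquad \phi_2(w)=(w-\alpha)_+,\\
m_i(t,\ell,s)=\frac1{n}\,\E\min\Big\{\sum_{x\in\Dom(\sigma)}\phi_i(w_x):\ \cE(\sigma)\le sn\Big\}.
\end{gather*}
Thus $m_1$ is near one when no labeling of small energy can split the boxes. The following theorem does not use Assumption 1.

\begin{theorem}\label{thm:criterion}
Let $d\ge5$ and $\theta_0>0$. Let $h\le h_0(\theta_0)$, $\alpha\in(0,1)$ and $s_0\le s_*(h,\alpha)$. Suppose that at some time $t_0$,
\[
\delta(t_0)\le s_0^{C_1},\qquad m_1(t_0,2,s_0)\ge1-h,\qquad m_2(t_0,2,s_0)\ge2\theta_0,
\]
and that $\log W-2t_0\ge q_*(h,\alpha,s_0)$. Then $\bar w(t)\ge m_2(t_0,2,s_0)-h$ for every $t$, provided $L$ is large in terms of $t$, $W$ and these parameters.
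\end{theorem}

\subsection{Concentration}

Let $g=n/r=e^{-t}W\ell^d$ be the mean number of open sites in a box, and put
\[
Q(t,\ell)=e^{-2t}W\ell^d=\frac{n^2}{r|\Lambda|}.
\]
Consider at most $e^{ur}$ random variables, with $u\ge1$. Suppose that each changes by at most $b$ when the lifetime and the potential of one site are changed. By (A5), with probability tending to one as $L\to\infty$, all of them are within
\begin{equation}\label{eq:conc}
Cb\,(u/Q)^{1/2}\,n
\end{equation}
of their means. Lemma \ref{lem:basic}(i) supplies the bounded differences.

\subsection{Growth of the diffusion length}

Let $\chi_p(a,i)=e^{\mathrm i p\cdot a}$ be a plane wave on the torus, with $p\in(-\pi,\pi]^d$, and put $\hat\cE(t,p)=\E\cE(\chi_p)/n$. If $f$ depends only on the cell $a$, translation invariance gives
\begin{equation}\label{eq:parseval}
\E\cE(f)=n\sum_p\hat\cE(t,p)|\tilde f(p)|^2,\qquad f=\sum_p\tilde f(p)\chi_p .
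\end{equation}
We say that $\mathsf F(t,\rho)$ holds if $\hat\cE(t,p)\ge\theta_0/50$ whenever $|p|_\infty\ge\rho$.

\begin{lemma}\label{lem:fourier}
Let $h$ be small in terms of $\theta_0$. Suppose that $\E\Phi(A(t))\le hn$, $\bar w(t)\ge\theta_0$ and $Q(t,\ell)\ge h^{-3}$.
\begin{enumerate}
\item[(i)] If $\ell=2$, then $\mathsf F(t,1)$ holds.
\item[(ii)] If $\rho\le1$ and $60\le\tau\le120$, then $\mathsf F(t,\rho)$ implies $\mathsf F(t+\tau,e^{-0.45\tau}\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply earlier results to real and imaginary parts separately. The functions $F$ have an $h$-net of size $(C/h)^{2r}$. By \eqref{eq:conc}, with high probability the sums involving $F$ below are within $Chn$ of their means, for all $F$ at once.

(i) For $|p|_\infty\ge1$, the mean square distance from $\chi_p$ to any $F$ is at least $\sin^2\frac12\ge\frac15$. Lemma \ref{lem:flat}(i) gives $\theta_0/5\le2\hat\cE(t,p)+Ch$.

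(ii) By Lemma \ref{lem:flat}(iii), $\delta(t)\le C\sqrt h$. Apply Proposition \ref{prop:step} with $\pi_x\equiv1/M$, $M=e^\tau$, and let $u$ be the extension of $\chi_p$ from $A'=A(t+\tau)$. Choose $F$ for $u$ by Lemma \ref{lem:flat}(i). Since $\cE(F)\le2\cE(u)+4\sum w|u-F|^2$,
\[
\cE(F)+\sum_{x\in A'}w_x|\chi_p(x)-F_x|^2\le12\,\cE'(\chi_p)+C(\err+\Phi).
\]
For fixed $F$, by \eqref{eq:parseval}, the mean of the left side is at least
\[
n\hat\cE(t,p)|\tilde F(p)|^2+\frac{n\theta_0}M|1-\tilde F(p)|^2\ge\frac n2\min\Big\{\hat\cE(t,p),\frac{\theta_0}M\Big\}.
\]
Hence
\[
\hat\cE(t+\tau,p)\ge\tfrac1{24}\min\{M\hat\cE(t,p),\theta_0\}-Ch^c .
\]
We have $\hat\cE(t,jp)\le j^2\hat\cE(t,p)$ for integers $j$. So $\mathsf F(t,\rho)$ implies $\hat\cE(t,p)\ge\theta_0|p|_\infty^2/200\rho^2$ for $|p|_\infty\le\rho$. The minimum above is therefore $\theta_0$ for $|p|_\infty\ge15e^{-\tau/2}\rho$. Finally, $15e^{-\tau/2}\le e^{-0.45\tau}$.
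\end{proof}

\subsection{Homogeneity}

The next lemma improves a bound on an average over boxes to a bound on nearly every box. It prevents errors from accumulating when the boxes are enlarged. For $a\in\ell\Z^d$ put
\[
d_{X,a}(\sigma)=\Big(1-\frac1{2g}\max_j\Big[\sum_{x\in X,\,\sigma(x)=j}\phi_1(w_x)+\sum_{x\in X+a,\,\sigma(x)=j}\phi_1(w_x)\Big]\Big)_+ .
\]
This quantity can only increase when $\sigma$ is refined.

\begin{lemma}\label{lem:homog}
Fix $a$. Let $\zeta\le\alpha$ be small and let $Q\ge\zeta^{-7}$. Suppose that with probability at least $\frac12$, every $\sigma$ with $\cE(\sigma)\le\zeta n$ satisfies $\sum_Xd_{X,a}(\sigma)\le r/100$. Then, with probability tending to one as $L\to\infty$, every $\sigma$ with $\cE(\sigma)\le\zeta^3n$ has $d_{X,a}(\sigma)\le\frac1{10}$ in all but $\zeta r$ boxes.
\end{lemma}

\begin{proof}
For a set $\mathcal X$ of boxes let
\[
\Xi(\mathcal X)=\max_\sigma\Big\{g\sum_{X\in\mathcal X}d_{X,a}(\sigma)-\zeta^{-1}\cE(\sigma)\Big\}.
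\]
These $2^r$ variables have differences bounded by $C/\zeta$. By \eqref{eq:conc}, on an event $\Omega$ of probability tending to one they are all within $\zeta^2n$ of their means. The means are invariant under translation of $\mathcal X$.

Suppose the conclusion fails at some point of $\Omega$. At that point $\Xi(\mathcal X)\ge\zeta n/10-\zeta^2n$ for a set $\mathcal X$ of $\lceil\zeta r\rceil$ boxes. Choose a second point of $\Omega$ at which the event in the hypothesis occurs. There $\Xi(\mathcal X+b)\ge\zeta n/12$ for every $b\in\ell\Z^d$. A maximizer $\sigma_b$ satisfies
\[
\cE(\sigma_b)\le\zeta^2n,\qquad\sum_{X\in\mathcal X+b}d_{X,a}(\sigma_b)\ge\zeta r/12 .
\]
Take $\lfloor1/\zeta\rfloor$ independent uniform translations $b$, and let $\sigma$ be the common refinement of the corresponding $\sigma_b$. Then $\cE(\sigma)\le\zeta n$. A box of one translate avoids all the others with probability at least $\frac13$. So the mean of $\sum_Xd_{X,a}(\sigma)$ is at least $\lfloor1/\zeta\rfloor\zeta r/36>r/100$, a contradiction.
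\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

\noindent
1. We define the scales. Given $t_k$ and $s_k$, put
\[
q_k=\log W-2t_0+\tfrac15(t_k-t_0),\qquad T_k=\frac{q_k}{4C_2},\qquad t_k'=t_k+6\log(1/s_k),
\]
where $C_2$ belongs to $\alpha/2$ in Theorem \ref{thm:stable}. Let $\ell_k$ be the least power of two that is at least $2e^{0.44(t_k-t_0)}$. Since $0.44d-2\ge\frac15$,
\[
Q(t_k,\ell_k)\ge e^{q_k}.
\]
This is the only use of $d\ge5$.

Put $s_{k+1}=(4/T_k)^{1/C_1}$. By \eqref{eq:budget} there is $t_{k+1}\in[t_k'+T_k/4,\,t_k'+T_k/2]$ with $\delta(t_{k+1})\le s_{k+1}^{C_1}$. The $q_k$ grow geometrically, so for any $c>0$ the sum $\sum_ks_k^c$ is as small as we wish. The intervals $I_k=[t_k',t_k'+T_k]$ cover $[t_0',\infty)$, and $Q(t,\ell_k)\ge e^{q_k/3}$ on $I_k$.

Write $m_i^k=m_i(t_k,\ell_k,s_k)$. We prove by induction that
\begin{equation}\label{eq:induct}
m_i^{k+1}\ge m_i^k-\eta_k,\qquad \eta_k=C(s_k^c+s_{k+1}^c),\qquad i=1,2 .
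\end{equation}
Here $c$ and $C$ depend only on $\alpha$ and $d$, and we arrange that $\sum\eta_k\le h$. The theorem follows, because $\bar w$ is nonincreasing and $\bar w(t_k)\ge m_2^k$. Assume \eqref{eq:induct} for the indices below $k$. Then $m_1^k\ge1-2h$ and $m_2^k\ge2\theta_0-h$. Call a quantity \emph{small} if its mean is at most $\eta_kn$, for suitable $c$ and $C$.

\smallskip\noindent
2. Apply Lemma \ref{lem:extract} at time $t_k$, with boxes of side $\ell_k$. It gives a set $B$, and we put $B(t)=B\cap A(t)$. For $t\ge t_k$,
\begin{equation}\label{eq:mass}
\E\sum_{x\in B(t)}\phi_i\big(w_x^{A(t_k)}\big)\ge m_i^k\,n(t).
\end{equation}
In particular $\E|A(t)\setminus B(t)|\le2hn(t)$. With probability $1-C\sqrt{s_k}$, the set $B(t_k')$ satisfies the hypotheses of Theorem \ref{thm:stable} with $\alpha/2$ and $\eps=s_k^{1/3}$, for all times up to $T_k$. Hence for $t\in I_k$,
\begin{equation}\label{eq:leg}
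\Phi(B(t))+\|w^{B(t)}-w^{A(t_k)}\|_{\ell^1(B(t))}\quad\text{is small.}
\end{equation}

By Lemma \ref{lem:basic}(i), it follows that $\E\Phi(A(t))\le Chn(t)$ and $\bar w(t)\ge\theta_0$ on $I_k$, with $C$ absolute. The same holds on the earlier intervals with their own boxes. Repeated use of Lemma \ref{lem:fourier} gives $\mathsf F(t_{k+1},\rho)$ with $\rho=e^{-0.45(t_{k+1}-t_0')}$. If $q_*$ is large, then
\begin{equation}\label{eq:range}
(d\,\ell_{k+1}\rho)^2\le h .
\end{equation}

\smallskip\noindent
3. From now on $t=t_{k+1}$ and $\zeta=s_{k+1}^{1/3}$. The boxes still have side $\ell_k$. We compare $A(t)$ with $B(t)$. The set $B$ was chosen at time $t_k$, so the potentials on $A(t)\setminus B(t)$ are independent of $B(t)$ and $S^{A(t)}$. Apply Proposition \ref{prop:step} with $\pi_x=1$ on $B(t)$ and $\pi_x=s_{k+1}^{c'}$ elsewhere, for a small $c'>0$. Then close the remaining sites outside $B(t)$ by Lemma \ref{lem:basic}(i). We find that
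\[
\max_{|f|\le1}\big(\cE^{B(t)}(f)-\cE(f)\big)\quad\text{and}\quad\|w^{B(t)}-w\|_{\ell^1(B(t))}\quad\text{are small.}
\]
Combine this with \eqref{eq:mass}, \eqref{eq:leg} and Lemma \ref{lem:flat}(ii). We obtain two facts.
\begin{enumerate}
\item[(a)] $\E\sum_{x\in B(t)}\phi_i(w_x)\ge(m_i^k-\eta_k)n$.
\item[(b)] Uniformly over $\sigma$ with $\cE(\sigma)\le\zeta n$, all but a small number of sites of $B(t)$ carry the most frequent label of their set $B(t)\cap X$.
\end{enumerate}

\smallskip\noindent
4. We check the hypothesis of Lemma \ref{lem:homog} for $|a|_\infty\le\ell_{k+1}$. Let $\bar\sigma(X)$ be the label of largest $\phi_1(w)$-mass in $X$. By (a), (b) and Markov's inequality, the following holds with probability at least $\frac34$, for all $\sigma$ with $\cE(\sigma)\le\zeta n$: the open sites with $\sigma=\bar\sigma$ have total $\phi_1(w)$-mass at least $(1-Ch)n$. Then $\sigma\ne\bar\sigma$ on at most $Chn$ open sites, so $\cE(\bar\sigma)\le Chn$.

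Let $F$ be the random coloring of $\bar\sigma$. By \eqref{eq:conc} and \eqref{eq:parseval}, the average of $\sum_p\hat\cE(t,p)|\tilde F(p)|^2$ over the coloring is at most $Ch$. By $\mathsf F(t,\rho)$ and \eqref{eq:range}, the average of $\sum_p|1-e^{\mathrm ip\cdot a}|^2|\tilde F(p)|^2$ is at most $Ch/\theta_0$. This average is twice the fraction of boxes with $\bar\sigma(X)\ne\bar\sigma(X+a)$. The numbers $|A_X|$ are concentrated at $g$. Therefore
\[
\sum_Xd_{X,a}(\sigma)\le Chr/\theta_0\le r/100 .
\]

\smallskip\noindent
5. Let $\cE(\sigma)\le s_{k+1}n=\zeta^3n$. By Lemma \ref{lem:homog}, for each $a$ as above, $d_{X,a}(\sigma)\le\frac1{10}$ in all but $\zeta r$ boxes. By Chebyshev's inequality, all but an expected fraction $C/g$ of the boxes have $|A_X|\le1.01g$, and have $B(t)\cap X$ either empty or of size at least $0.55g$. We call the other boxes atypical.

If $X$ and $X+a$ are typical and $d_{X,a}\le\frac1{10}$, then $\bar\sigma(X)=\bar\sigma(X+a)$. Average this over $a$, and also use the case $a=0$. It follows that in all but a fraction $C\eta_k$ of the boxes, in expectation, at least $0.9g$ sites of $A^\circ$ carry the label $\bar\sigma(X)$, and $\bar\sigma(X)$ is the most frequent value of $\bar\sigma$ in the box of side $\ell_{k+1}$ containing $X$. So the set $\Dom(\sigma)$ for the larger boxes contains all but a small number of the sites of $A^\circ$ with $\sigma=\bar\sigma$.

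In a typical box with $d_{X,0}\le\frac1{10}$, at most $0.11g$ open sites have $\sigma\neq\bar\sigma$. Hence $\bar\sigma(X)$ is the most frequent label of $B(t)\cap X$ when this set is nonempty. By (b), $\Dom(\sigma)$ contains all but a small number of the sites of $B(t)\cap A^\circ$, uniformly in $\sigma$. Since $\phi_i(w)$ vanishes off $A^\circ$, (a) gives \eqref{eq:induct}. \qed

\section{The initial scale and the spectral type}\label{sec:initial}

\subsection{Overlaps on the tree}

For an edge $\Gamma=\{y,y'\}$, let $\mathcal J$ be the $\Gamma\times\Gamma$ block of $\Im G^{A(t)}(E)$.

\begin{lemma}\label{lem:tree}
Let $\theta_\T(E)>0$. On $\T$, as $t\to\infty$, the quantities $1-|s_y(E,t)|^2$ and $|\mathcal J_{yy'}|^2/\mathcal J_{yy}\mathcal J_{y'y'}$ converge in probability to limits that are almost surely positive.
\end{lemma}

\begin{proof}
If $y$ and $y'$ are closed, the block of $G^{A(t)}(z)$ is the inverse of
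\[
\begin{pmatrix}v_y-z-\Sigma&\kappa\\ \kappa&v_{y'}-z-\Sigma'\end{pmatrix}.
\]
The self-energies $\Sigma,\Sigma'$ of the two half-trees are iid and independent of $v_y,v_{y'}$. They are tight by spectral averaging. By Lemma \ref{lem:local} they converge in probability as $z\to E$ and then $t\to\infty$. The limit satisfies
\[
\Sigma=\sum_{j=1}^K\frac{\kappa^2}{v_j-E-\Sigma_j}
\]
with independent copies $\Sigma_j$. So $p=\P\{\Im\Sigma=0\}$ satisfies $p=p^K$. The value $p=1$ would give $\theta_\T(E)=0$. Hence $\Im\Sigma>0$ almost surely, and the first limit is positive.

The imaginary part of the determinant above is a nonconstant affine function of $v_y$. It is therefore nonzero almost surely, and so is the limit of $\mathcal J_{yy'}$.
\end{proof}

\subsection{Verification of the criterion}

\begin{prop}\label{prop:initial}
Suppose that $E_W\to E$ and $\theta_\T(E)>0$, and let $h>0$. There are $\alpha,s>0$ such that for each $\delta_0>0$ there is $T$ with the following property. For large $W$ and $L$, at energy $E_W$, there is a time $t_0\le T$ with
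\[
\delta(t_0)\le\delta_0,\qquad m_1(t_0,2,s)\ge1-h,\qquad m_2(t_0,2,s)\ge\theta_\T(E)-h .
\]
\end{prop}

\begin{proof}
We choose small numbers $\eps,b_1,b,a$ in this order, and we may assume that $\delta_0$ is smaller still.

\smallskip\noindent
1. Split $A=A(t)$ into $Y$ and $A_1$ by putting each site in $Y$ with probability $a$. Then $Y$ has the law of $A(t_0)$ with $t_0=t-\log a$, and $A_1$ has the law of $A(t_1)$ with $t_1=t-\log(1-a)$. By \eqref{eq:budget} we can choose $t$ beyond any prescribed time, and in a bounded range, so that $\delta(t),\delta(t_0),\delta(t_1)\le\delta_0$. Let $n=n(t)$. We write $\mathcal Z\lesssim z$ if $\mathcal Z$ is bounded by a variable that does not depend on $f$ and has mean at most $Cz$.

Let $f$ be a function on $Y$ with $|f|\le1$ and $\cE^Y(f)\le a^2n$. By Proposition \ref{prop:step} it has an extension $u$ to $A$ with $|u|\le1$ and $\cE^A(u)\lesssim a^2n$.

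\smallskip\noindent
2. For $y\notin A_1$, let $\nu_y$ be row $y$ of $P^{A_1\cup\{y\}}$ and let $w_y$ be its mass. Put
\[
U_y=\frac{\nu_y\cdot u}{w_y},\qquad \mathsf v_y=\nu_y\cdot(u-U_y)^2=\nu_y\cdot u^2-\frac{(\nu_y\cdot u)^2}{w_y}.
\]
Set $U_y=0$ where it is not defined. For $y\in Y$, closing $Y\setminus\{y\}$ changes row $y$ of $S^A$ by $P(y,Y)$ in mean square, by Lemma \ref{lem:basic}(ii). Since $\E\sum_{y\in Y}P(y,Y)\le a^2n$,
\begin{equation}\label{eq:probe}
\sum_{y\in Y}\big(\mathsf v_y+w_y(f_y-U_y)^2\big)=\sum_{y\in Y}\nu_y\cdot(u-f_y)^2\lesssim a^2n .
\end{equation}

Given $A_1$ and all potentials, $Y$ is a Bernoulli sample of $\Lambda\setminus A_1$ with density comparable to $ae^{-t}$. Lemma \ref{lem:sample} applies to it, with an expected error at most
\[
Cn\big(\delta(t_1)^{1/2}+(e^{-t}W)^{-1/2}\big)\le a^2n .
\]
Applying it to the two terms of $\mathsf v_y$ we get $\sum_{y\notin A_1}\mathsf v_y\lesssim a|\Lambda|$.

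\smallskip\noindent
3. Let $\varphi_y$ be the restriction to $A_1$ of row $y$ of $G^{A_1}(E)$, normalized in $\ell^2$. Changing the potential at $y$ multiplies this row by a scalar, so $|\varphi_y|^2=\nu_y/w_y$. By the Ward identity, $|\langle\varphi_y,\varphi_{y'}\rangle|^2$ is the ratio in Lemma \ref{lem:tree}, taken on the torus. Also
\[
(U_y-U_{y'})\langle\varphi_y,\varphi_{y'}\rangle=\langle\varphi_y,(u-U_{y'})\varphi_{y'}\rangle-\langle(u-U_y)\varphi_y,\varphi_{y'}\rangle .
\]
Suppose that $y,y'\notin A_1$ are neighbors and that $w_y$, $w_{y'}$ and $|\langle\varphi_y,\varphi_{y'}\rangle|^2$ are at least $b$. Then
\[
(U_y-U_{y'})^2\le2b^{-2}(\mathsf v_y+\mathsf v_{y'}).
\]
By Lemmas \ref{lem:local} and \ref{lem:tree}, the other edges form an expected fraction at most $\beta(b)$, if $t$ and then $W$ and $L$ are large. The function $\beta$ depends only on the tree and on $E$, and $\beta(b)\to0$ as $b\to0$. We choose it so that it also bounds the probability that $w_y<b$.

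Assumption 1(2) now gives $F$, constant on the boxes of side two, with
\[
\sum_y(U_y-F_y)^2\lesssim\big(ab^{-2}+\beta(b)\big)|\Lambda| .
\]
Use Lemma \ref{lem:sample} again to restrict $\sum w_y|U_y-F_y|$ to $Y$. Together with \eqref{eq:probe} this gives
\[
\|f-F\|_{\ell^1(Y)}\lesssim\Big(b_1^{-1}\big(ab^{-2}+\beta(b)\big)^{1/2}+\beta(b_1)\Big)an\le\eps\,n(t_0).
\]

\smallskip\noindent
4. Put $s=\eps a$. If $\cE^Y(\sigma)\le sn(t_0)$, then the random coloring of $\sigma$ has energy at most $a^2n$ with probability at least $1-\eps$. As in Lemma \ref{lem:flat}(ii), step 3 shows that all but an expected $C\eps n(t_0)$ sites of $Y$ carry the most frequent label of their box, uniformly in $\sigma$. By Lemmas \ref{lem:local} and \ref{lem:tree} we can choose $\alpha\le\eps$ so that $w^Y\ge2\alpha$ at all but an expected $\eps n(t_0)$ sites. Also $\bar w(t_0)\ge\theta_\T(E)-\eps$. So $\Dom(\sigma)$ omits at most $C\eps n(t_0)$ sites in expectation, and the claim follows for small $\eps$.
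\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent
1. Let $E_W\to E$. By Lemma \ref{lem:local}, $\limsup\theta_W(E_W)$ is at most the value of $\bar w(t)$ on the tree, for every $t$. So it is at most $\theta_\T(E)$.

Suppose $\theta_\T(E)>0$. Put $\theta_0=\theta_\T(E)/3$ and take $h$ small. Take $\alpha$ and $s$ from Proposition \ref{prop:initial}, and let $s_0=\min\{s,s_*\}$ and $\delta_0=s_0^{C_1}$. Decreasing $s$ can only increase $m_i$. So the hypotheses of Theorem \ref{thm:criterion} hold for large $W$ and $L$. Letting $L\to\infty$ and then $t\to\infty$ we obtain $\theta_W(E_W)\ge\theta_\T(E)-2h$ for large $W$.

Thus $\theta_W(E_W)\to\theta_\T(E)$ whenever $E_W\to E$. This implies that $\theta_\T$ is continuous and that the convergence is locally uniform, which proves (i).

\smallskip\noindent
2. By (i), for large $W$ we have $\theta_W>0$ on an open interval $I'\supset I$. For almost every $E\in I'$, the event that $\Im G_{xx}(E+i0)>0$ for some $x$ has positive probability. It is translation invariant, so it has probability one.

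The graph $\G_W$ is connected and the potentials have densities. By the theorem of Jak\v si\'c and Last \cite{JL}, the spectral measures $\mu_x$ of the sites are almost surely mutually equivalent. Hence almost surely $\Im\gamma_x(E+i0)>0$ for every $x$ and almost every $E\in I'$. In particular $I'\subset\sigma(H_W)$.

The singular part of $\mu_x$ in $I'$ is carried by the set of energies at which $\gamma_x(E+i0)$ fails to exist in the open upper half-plane. This set has Lebesgue measure zero and does not depend on $v_x$. By spectral averaging \cite{SW}, it has $\mu_x$-measure zero for almost every $v_x$. This proves (ii). \qed

\section{Appendix: Standard inequalities}\label{sec:app}

\noindent\textbf{(A1)} \emph{Grothendieck factorization} \cite{Pi}. For a real matrix $M$ there are probability vectors $\mu,\nu$ such that
\[
|\langle f,Mg\rangle|\le2\|M\|_\square\|f\|_{L^2(\mu)}\|g\|_{L^2(\nu)}\quad\text{for all }f,g .
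\]

\smallskip\noindent\textbf{(A2)} \emph{Schur multipliers} \cite{Pi}. For vectors $a_x,b_y$ in a Hilbert space, the matrix with entries $M_{xy}\langle a_x,b_y\rangle$ has norm at most $\|M\|\max_x\|a_x\|\max_y\|b_y\|$.

\smallskip\noindent\textbf{(A3)} \emph{Freedman's inequality} \cite{Fr,vdG}. Consider a real martingale, in discrete or continuous time, that starts at zero, has jumps bounded by $b$, and has predictable quadratic variation at most $V$. It exceeds $x$ with probability at most $\exp(-x^2/(2V+2bx))$.

\smallskip\noindent\textbf{(A4)} \emph{The noncommutative Burkholder--Gundy inequality} \cite{PX}. For Hermitian matrix martingale differences $R_j$ and an integer $p\ge1$,
\[
\E\tr\Big(\sum_jR_j\Big)^{2p}\le C_p\,\E\tr\Big(\sum_jR_j^2\Big)^p ,
\]
with $C_p$ independent of the size of the matrices.

\smallskip\noindent\textbf{(A5)} \emph{McDiarmid's inequality} \cite{Mc}. A function of $N$ independent variables with differences bounded by $b$ deviates from its mean by more than $x$ with probability at most $2\exp(-2x^2/Nb^2)$.

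\begin{thebibliography}{99}
\bibitem{AAT} R.~Abou-Chacra, P.~W.~Anderson, D.~J.~Thouless, A selfconsistent theory of localization, \emph{J. Phys. C} \textbf{6} (1973).
\bibitem{AL} A.~Aggarwal, P.~Lopatto, Mobility edge for the Anderson model on the Bethe lattice, preprint (2025).
\bibitem{AM} M.~Aizenman, S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} \textbf{157} (1993).
\bibitem{AW} M.~Aizenman, S.~Warzel, Resonant delocalization for random Schr\"odinger operators on tree graphs, \emph{J. Eur. Math. Soc.} \textbf{15} (2013).
\bibitem{AS} N.~Anantharaman, M.~Sabri, Quantum ergodicity on graphs: from spectral to spatial delocalization, \emph{Ann. of Math.} \textbf{189} (2019).
\bibitem{Ba} V.~Bapst, The large connectivity limit of the Anderson model on tree graphs, \emph{J. Math. Phys.} \textbf{55} (2014).
\bibitem{BC} C.~Bordenave, B.~Collins, Eigenvalues of random lifts and polynomials of random permutation matrices, \emph{Ann. of Math.} \textbf{190} (2019).
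\bibitem{BH} B.~Brodie, P.~D.~Hislop, The density of states and local eigenvalue statistics for random band matrices of fixed width, arXiv preprint (August 2020).
\bibitem{Dr} R.~Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.
\bibitem{DYYY} S.~Dubova, F.~Yang, H.-T.~Yau, J.~Yin, Delocalization of non-mean-field random matrices in dimensions $d\ge3$, arXiv:2507.20274.
\bibitem{ER} L.~Erd\H os, V.~Riabov, The zigzag strategy for random band matrices, preprint (2025).
\bibitem{FZ} J.~Fan, G.~Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.
\bibitem{Fr} D.~Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} \textbf{3} (1975).
\bibitem{vdG} S.~van de Geer, Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes, \emph{Ann. Statist.} \textbf{23} (1995).
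\bibitem{JL} V.~Jak\v si\'c, Y.~Last, Spectral structure of Anderson type Hamiltonians, \emph{Invent. Math.} \textbf{141} (2000).
\bibitem{Kl} A.~Klein, Extended states in the Anderson model on the Bethe lattice, \emph{Adv. Math.} \textbf{133} (1998).
\bibitem{KS} R.~Kyng, S.~Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, \emph{Proc. FOCS} (2016).
\bibitem{LT} M.~Ledoux, M.~Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.
\bibitem{LL} S.~Liu, P.~Lopatto, Mobility edge for the Anderson model on random regular graphs, arXiv:2603.14230.
\bibitem{Ll} P.~Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states, \emph{J. Phys. C} \textbf{2} (1969).
\bibitem{Mc} C.~McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.
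\bibitem{Mi} N.~Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} \textbf{177} (1996).
\bibitem{OA} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.
\bibitem{Pi} G.~Pisier, Grothendieck's theorem, past and present, \emph{Bull. Amer. Math. Soc.} \textbf{49} (2012).
\bibitem{PX} G.~Pisier, Q.~Xu, Non-commutative martingale inequalities, \emph{Comm. Math. Phys.} \textbf{189} (1997).
\bibitem{SW} B.~Simon, T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl. Math.} \textbf{39} (1986).
\bibitem{YY} H.-T.~Yau, J.~Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
\end{thebibliography}

\end{document}
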